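# The Cai-Fürer-Immerman query on unordered graphs: Bounded degree and hypercubes are in Choiceless Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Cai-Fürer-Immerman (CFI) query is the standard benchmark for logics within polynomial time. Over unordered base graphs it has been expected to be too hard for *Choiceless Polynomial Time* (CPT), with hypercubes as the main candidate. We prove that it is CPT-definable over all base graphs of bounded degree, and over the hypercubes. On arbitrary base graphs we obtain a choiceless quasi-polynomial algorithm. We also show that every base graph admits a fully symmetric hereditarily finite set of polynomial size with which fixed-point logic decides the query. So symmetry and size alone cannot give a lower bound for any class of base graphs. Whether a single CPT program works for all degrees remains open.

## 1 Introduction and results

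The construction of Cai, Fürer and Immerman [7] turns a connected *base graph* into two non-isomorphic graphs, an even and an odd one. Deciding which is which, the *CFI query*, is easy in polynomial time but impossible in fixed-point logic with counting. Blass, Gurevich and Shelah [6] raised the question whether their logic CPT can do it. Dawar, Richerby and Rossman [8] gave a CPT algorithm for linearly ordered base graphs. Pakusa, Schalthöfer and Selman [19] extended this to preordered base graphs with colour classes of logarithmic size, and to base graphs of linear maximum degree. An extension to polylogarithmic classes with additional structure appears in [16].

For unordered base graphs the question has stayed open, even for cubic graphs, and the expected answer was negative. Pago [17] proposed these instances as candidates for a lower bound in the extended polynomial calculus, which would carry over to CPT. He also proved for hypercubes that two natural ways of generalising the known algorithms fail [15, 18]. A recent preprint [14] separates CPT from polynomial time, but it uses different structures, namely grids with non-abelian gadgets, and does not settle the CFI query.

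We show that the answer is positive in the central cases. Throughout, the base graph has $n$ vertices and maximum degree $d$, and its CFI graphs have $N$ vertices.

**Theorem 1.** *There is a choiceless program that decides the CFI query on all unordered base graphs with resources $n^{O(d^2)}$. In particular, the query is CPT-definable over every class of base graphs of bounded degree.*

Since $N\ge 2^{d-1}$, this bound is at most $N^{O(\log^2N)}$. To our knowledge, no subexponential choiceless algorithm was known before.

Hypercubes have unbounded degree and need a different argument. A set of vertices is *resolving* if every vertex is determined by its distances to the members of the set.

**Theorem 2.** *For every $k$, the CFI query is CPT-definable over the class of base graphs in which the closed neighbourhoods of some $k$ vertices together form a resolving set. For $k=1$, this class contains the hypercubes, the Hamming graphs and the Johnson graphs.*

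Consequently, the approach suggested in [17] cannot succeed on these instances.

**Corollary 3.** *Let $\mathcal K$ consist of the CFI graphs over the hypercubes, or over a sequence of base graphs of bounded degree with pairwise distinct values of $N$. Then the degree-3 extended polynomial calculus distinguishes all graphs in $\mathcal K$ with refutations of polynomial size. The extension axioms have the restricted form described in [17, Theorem 1].*

For base graphs of arbitrary degree we prove a non-uniform polynomial bound.

**Theorem 4.** *There are a constant $c$ and a sentence $\psi$ of least fixed-point logic such that every base graph $G$ has a hereditarily finite set $\mu_G$ over the edge nodes of its CFI graphs with these properties:*

1. *The transitive closure of $\mu_G$ has at most $N^c$ elements.*
2. *$\mu_G$ is fixed by all edge flips and all automorphisms of $G$.*
3. *A CFI graph over $G$ is even if and only if it satisfies $\psi$ when extended by the transitive closure of $\mu_G$, the membership relation, and a constant for $\mu_G$.*

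The set $\mu_G$ is the same for the even and the odd instance. The lower bounds in [8] and [14] rest on showing that a small symmetric family of sets cannot help a logic with boundedly many variables. By Theorem 4, this is false for CFI graphs over every class of base graphs, unless further restrictions such as the rank bound of [8] are imposed.

Like the earlier algorithms [1, 8, 19], ours represent parities by nested sets. The first new ingredient is that we compute a parity in many ways at once and then identify the results. This replaces the preorder by a weaker object, which we call a *dissection*.

The second is a choiceless construction of dissections for bounded degree. It borrows the distance layers of Luks [13] and the labelling cosets of Babai and Luks [4]. Unlike those algorithms, it never computes the automorphism group of the graph. It only keeps one small group at each node of a tree, and rebuilds these groups after every layer so that their sizes do not accumulate.

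## 2 Preliminaries

We write $[m]=\{1,\dots,m\}$ and identify a linear order on a set $C$ with a bijection $C\to[|C|]$.

**Choiceless computation.** CPT always includes counting [5]. A choiceless program computes with the hereditarily finite sets over its input. It has comprehension, cardinalities and iteration, but cannot pick an element from a set. Its *resources* are the number of steps and the number of distinct objects in the transitive closures of the sets it builds. CPT consists of the programs with polynomial resources. We describe programs in words, using three standard facts.

- A computation can be run in parallel for all elements of a constructed set. If all runs return the same object, we obtain this object without making a choice.
- Structures with universe $[m]$ can be compared lexicographically and passed to any polynomial-time algorithm.
- The set of all linear orders on a set, or of all functions from a set into prescribed sets of numbers, can be generated with resources polynomial in its size.

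**Permutation groups.** We refer to [9] for background. Let $\Gamma_d$ be the class of finite groups all of whose composition factors embed into $S_d$. It is closed under subgroups, quotients and extensions. In a connected graph of maximum degree $d$, the stabiliser of a vertex in the automorphism group lies in $\Gamma_d$ [13]. We use the following theorem of Babai, Cameron and Pálfy, with the exponent due to Liebeck and Shalev.

**Theorem 5** ([3, 11]). *There is an absolute constant $c_0$ such that every primitive permutation group in $\Gamma_d$ of degree $m$ has order at most $m^{c_0d}$.*

## 3 Unordered CFI graphs

A *base graph* is a connected simple graph $G=(V,E)$ with at least three vertices. Let $E(v)$ be the set of edges at $v$. For $S\subseteq V$, the CFI graph $\mathfrak G^S$ is defined as follows.

- Every $e\in E$ has two adjacent *edge nodes* $e_0,e_1$. Exchanging them is called *flipping* $e$.
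- Every $v\in V$ has a *gadget*. It contains a node $v^X$ for each $X\subseteq E(v)$ such that $|X|$ is odd if $v\in S$, and even otherwise.
- The node $v^X$ is adjacent to $e_1$ for $e\in X$ and to $e_0$ for $e\in E(v)\setminus X$.

The graph $\mathfrak G^S$ is *even* if $|S|$ is even. Two CFI graphs over $G$ are isomorphic exactly if they have the same parity [7]. Their size satisfies $N\ge n$ and $N\ge 2^{d-1}$.

The input is the graph $\mathfrak G^S$ with a unary predicate for the edge nodes, and without any order. From it we recover $G$. The edges of $G$ are the pairs of adjacent edge nodes, and two other nodes lie in the same gadget exactly if they are adjacent to the same pairs.

If $G$ has minimum degree at least 3, the predicate is first-order definable, so our results then hold for plain graphs. Indeed, every 5-cycle consists of a pair $e_0,e_1$, two nodes of one gadget, and one further edge node. Hence an edge of $\mathfrak G^S$ has the form $e_0e_1$ if and only if every three-vertex path containing it lies on a 5-cycle.

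## 4 Dissections

**Definition 6.** A *splitting family* on a non-empty set $C$ is a family $\mathcal F$ of subsets of $C$ such that

- $\emptyset,C\in\mathcal F$, and $\mathcal F$ is closed under intersections, and
- every member with at least two elements is the disjoint union of two non-empty members.

Every splitting family contains all singletons. The intervals of a linear order are one example, and the subcubes of a hypercube are another.

**Lemma 7.** *If $\mathcal F,\mathcal F'$ are splitting families on $C$, then $\mathcal F\wedge\mathcal F'=\{A\cap B: A\in\mathcal F,\ B\in\mathcal F'\}$ is a splitting family containing both. If $\mathcal F,\mathcal F'$ are splitting families on $C$ and $C'$, then $\mathcal F\times\mathcal F'=\{A\times B: A\in\mathcal F,\ B\in\mathcal F'\}$ is a splitting family on $C\times C'$.*

*Proof.* Both families are closed under intersections. A product with at least two elements is split by splitting a factor. If $|A\cap B|\ge2$, take $A$ inclusion-minimal among the members of $\mathcal F$ that have this intersection with $B$, and split it as $A_0\uplus A_1$. By minimality, both sets $A_i\cap B$ are non-empty. ∎

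A *tree* on a non-empty set $X$ is a family of non-empty subsets that contains $X$ and all singletons, and in which any two members are nested or disjoint. It has fewer than $2|X|$ nodes. The *children* of an inner node $t$ are the maximal members properly contained in $t$. They form a partition $\mathrm{ch}(t)$ of $t$.

**Definition 8.** A *dissection* of $X$ is a tree on $X$ together with a non-empty set $\Phi_t$ of splitting families on $\mathrm{ch}(t)$ for each inner node $t$. Its *size* is $|X|+\sum_t\sum_{\mathcal F\in\Phi_t}|\mathcal F|$.

Theorems 1 and 2 both depend on the following lemma. We first derive them from it, and prove it in Section 7.

**Lemma 9.** *There is a choiceless program that, given a CFI graph over $(V,E)$ and dissections of $V$ and of $E$, decides whether the graph is even. Its resources are polynomial in $N$ and in the sizes of the dissections.*

## 5 Hypercubes – Proof of Theorem 2

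A *coordinate system* on a set $X$ is a family $(f_z)_{z\in Z}$ of integer-valued functions that separates the elements of $X$. The index set $Z$ need not be ordered. A *box* is a set $\{x: f_z(x)\in I_z\text{ for all }z\}$, where the $I_z$ are intervals.

The boxes, together with $\emptyset$, form a splitting family. Indeed, two elements of a box differ in some coordinate, and we can cut the interval of that coordinate between them. If $f_z$ takes $r_z$ values, there are at most $\prod_z r_z^2$ non-empty boxes, and they can be listed with resources polynomial in this bound.

Let $v_1,\dots,v_k$ be vertices as in the theorem. The program tries all such tuples in parallel. The functions
$$\mathrm{dist}(\cdot,v_i)\qquad\text{and}\qquad \mathrm{dist}(\cdot,u)-\mathrm{dist}(\cdot,v_i)\quad\text{for each neighbour $u$ of $v_i$}$$
form a coordinate system $(f_z)$ on $V$. Those of the second kind take at most three values, so $\prod_z r_z\le n^k3^{kd}=N^{O(k)}$. The boxes therefore give a one-level dissection of $V$ of polynomial size.

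For $E$ we use two levels, omitting any node that would have a single child. Call two edges *similar* if, for every $z$, the function $f_z$ has the same minimum and the same maximum on their endpoints. The similarity classes are the children of the root, and the minima and maxima form a coordinate system on them.

Now let $Q$ be a class. Its minimum and maximum differ for at least one $z$. Each such $z$ selects in every edge of $Q$ the endpoint with the smaller value of $f_z$. This endpoint determines the edge within $Q$, because the coordinates of the other endpoint can be read off from the minima and maxima. So the coordinates of the selected endpoint form a coordinate system on $Q$. Let $\Phi_Q$ contain the resulting family of boxes for each such $z$. This dissection has size $N^{O(k)}$, and Lemma 9 applies.

It remains to check the examples. In a Hamming graph on $\{0,\dots,q-1\}^m$, we have $x_i=a\neq0$ exactly if $x$ is closer to the word with the single non-zero entry $a$ at position $i$ than to the zero word. Hypercubes are the case $q=2$. In a Johnson graph, fix a vertex $B$. A vertex $x$ is closer to $(B\setminus\{i\})\cup\{j\}$ than to $B$ exactly if $i\in B\setminus x$ and $j\in x\setminus B$, and this information determines $x$. ∎

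*Proof of Corollary 3.* By [17, Theorem 1], the refutations exist if any two non-isomorphic graphs in $\mathcal K$ are distinguished by a CPT sentence, with a common polynomial resource bound and a common bound on the number of variables. Two such graphs differ either in size or in parity. Counting handles the first case, and Theorem 1 or 2 handles the second. ∎

## 6 Dissecting graphs of bounded degree – Proof of Theorem 1

**Definition 10.** A *frame* on a set $C$ is a set of linear orders of the form $\Lambda=\{\lambda\circ h: h\in H\}$, where $\lambda:C\to[|C|]$ is a bijection and $H\le\mathrm{Sym}(C)$ lies in $\Gamma_d$. A *framed tree* is a tree in which every inner node $t$ carries a frame $\Lambda_t$ on $\mathrm{ch}(t)$ whose group is trivial or primitive.

Frames are labelling cosets in the sense of [4], but we always store them as explicit sets of orders. The group $H$ is determined by $\Lambda$: it consists of the permutations $h$ with $\Lambda\circ h=\Lambda$. By Theorem 5, every frame in a framed tree on at most $n$ points has at most $n^{c_0d}$ elements. Replacing each order by its family of intervals turns a framed tree into a dissection of size $n^{O(d)}$.

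**Lemma 11.** *From a frame $\Lambda$ on $Y$, a framed tree on $Y$ can be computed with resources polynomial in $|\Lambda|+|Y|$.*

*Proof.* Assume $|Y|\ge2$, and let $H$ be the group of $\Lambda$. The group $\bar H=\lambda H\lambda^{-1}\le S_{|Y|}$ does not depend on $\lambda\in\Lambda$, and it acts on an ordered set.

If $\bar H$ is intransitive, let $\bar{\mathcal B}$ be its orbit partition. Otherwise, let $\bar{\mathcal B}$ be the system of maximal proper blocks returned by a fixed polynomial-time algorithm. These blocks may be singletons. Order the parts of $\bar{\mathcal B}$ by their least elements. Since $\bar{\mathcal B}$ is $\bar H$-invariant, the partition $\mathcal B=\lambda^{-1}(\bar{\mathcal B})$ of $Y$ is the same for all $\lambda\in\Lambda$.

We make $\mathcal B$ the set of children of $Y$. Every $\lambda\in\Lambda$ induces an order on $\mathcal B$. These orders form a frame whose group is the action of $H$ on $\mathcal B$, which is trivial or primitive.

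For $B\in\mathcal B$, let $\bar B$ be the first part of $\bar{\mathcal B}$ of the form $\lambda(B)$ with $\lambda\in\Lambda$. The orders $\lambda\in\Lambda$ with $\lambda(B)=\bar B$ form a coset of the stabiliser of $B$ in $H$. Their restrictions to $B$ therefore form a frame on $B$ with at most $|\Lambda|$ elements. We continue with all $B$ in parallel. ∎

The next lemma is the core of the construction.

**Lemma 12.** *Let $X$ and $Y$ be non-empty sets of size at most $n$. Let $\pi$ map every $y\in Y$ to a non-empty subset of $X$ of size at most $d$, such that no subset has more than $d$ preimages. Then from $\pi$ and a framed tree on $X$, a framed tree on $Y$ can be computed with resources $n^{O(d^2)}$.*

*Proof.* Regard each leaf of the given tree as its own only child, with the unique frame. Let $\mathcal P_0=\{X\}$, and let $\mathcal P_{i+1}$ be the set of children of the members of $\mathcal P_i$. For $m=|X|$, the partition $\mathcal P_m$ is discrete. Define
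$$\pi_i(y)=\{t\in\mathcal P_i: t\cap\pi(y)\ne\emptyset\},$$
and write $y\sim_i y'$ if $\pi_i(y)=\pi_i(y')$. Let $\sim_{m+1}$ be equality. Then $\sim_0$ has a single class, each $\sim_{i+1}$ refines $\sim_i$, and the classes of $\sim_m$ have at most $d$ elements.

For every $i\le m$ and every $\sim_i$-class $Z$, we construct a frame on the set $Z'$ of $\sim_{i+1}$-classes contained in $Z$. For $i=m$ we take all orders on $Z'$, of which there are at most $d!$.

Let $i<m$, and let $J$ be the common value of $\pi_i$ on $Z$. Then $|J|\le d$. Put $U=\biguplus_{t\in J}\mathrm{ch}(t)$. We identify each class in $Z'$ with the value of $\pi_{i+1}$ on it, so that $Z'$ becomes a family of subsets of $U$. Consider the following structure on $U$:
$$\mathfrak A=\big(\{(\mathrm{ch}(t),\Lambda_t): t\in J\},\ Z'\big).$$
Its automorphisms permute the at most $d$ sets $\mathrm{ch}(t)$. Those that fix each of these sets lie in the direct product of the groups of the frames $\Lambda_t$. Hence $\mathrm{Aut}(\mathfrak A)\in\Gamma_d$.

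Let $L$ be the set of all orders on $U$ obtained by ordering $J$ in any way, taking one order from each $\Lambda_t$, and concatenating. We can list $L$, because $|L|\le d!\cdot n^{c_0d^2}$. Each $\lambda\in L$ gives a copy $\lambda(\mathfrak A)$ on $[|U|]$. Let $\Lambda$ be the set of those $\lambda\in L$ whose copy is lexicographically least. For any $\lambda\in\Lambda$ we have
$$\Lambda=\lambda\circ\mathrm{Aut}(\mathfrak A).$$
Indeed, if $h\in\mathrm{Aut}(\mathfrak A)$, then $\lambda\circ h$ lies in $L$ and gives the same copy as $\lambda$. Conversely, two orders that give the same copy differ by an automorphism.

Every $\lambda\in\Lambda$ orders $Z'$ by comparing the sets $\lambda(z)\subseteq[|U|]$ lexicographically. These orders form a frame on $Z'$, whose group is the image of $\mathrm{Aut}(\mathfrak A)$ in $\mathrm{Sym}(Z')$.

Now apply Lemma 11 to each of these frames, and read the nodes of the resulting trees as subsets of $Y$. The leaves of the trees at level $i$ are the roots of the trees at level $i+1$. So all these subsets together form a tree on $Y$. Each of its inner nodes is an inner node of exactly one of the constituent trees, and inherits its frame from there. There are $O(n^2)$ pairs $(i,Z)$, and each needs resources $n^{O(d^2)}$. ∎

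The intermediate frames in this proof can have $n^{O(d^2)}$ elements. The output is again a framed tree, however, so its frames have at most $n^{c_0d}$ elements. The exponent therefore does not grow when the lemma is applied repeatedly.

*Proof of Theorem 1.* We run the following in parallel for every vertex $r$. Let $X_i$ be the set of vertices at distance $i$ from $r$. The set $X_0$ has a framed tree with one node. For $y\in X_{i+1}$, let $\pi(y)$ be its set of neighbours in $X_i$. This is a non-empty set of size at most $d$. All preimages of a given set are adjacent to a common vertex, so there are at most $d$ of them. Thus Lemma 12 yields framed trees on $X_1,X_2,\dots$ in turn.

We join these trees under a root $V$, whose frame consists of the single order $X_0<X_1<\cdots$. One more application of Lemma 12, with $\pi(e)$ the set of endpoints of $e$ and $n^2$ in place of $n$, gives a framed tree on $E$. We now have dissections of $V$ and $E$ of size $n^{O(d)}$. Since $N\le n^{O(d)}$, Lemma 9 decides the query within the stated bound, with the same answer for every $r$. ∎

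## 7 Adding bits without choices – Proof of Lemma 9

We form a $V\times E$ array of bits and add it up by rows and by columns. The gadgets determine the value of the first sum, and the edges determine the value of the second. The work lies in defining the two sums and comparing them.

### 7.1 Parity bits

A *bit* is a set with two elements, neither of which is distinguished. Fix a family $(T_x)_{x\in X}$ of input bits, and call the elements of $\Omega=\prod_xT_x$ *assignments*.

A *parity bit for* $A\subseteq X$ is a bit $P$ with a map $\mathrm{val}_P:\Omega\to P$, such that $\mathrm{val}_P(\alpha)=\mathrm{val}_P(\beta)$ exactly if $\alpha$ and $\beta$ differ at an even number of positions in $A$. The program stores only $P$, in a table that records its role. The map $\mathrm{val}_P$ occurs only in the correctness proof. The input $T_x$ is a parity bit for $\{x\}$. For $\emptyset$ we always use $\{0,1\}$ with constant value $0$.

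The definition determines two kinds of maps uniquely.

- If $P$ and $Q$ are parity bits for the same set, their *link* is the bijection $P\to Q$ that carries $\mathrm{val}_P$ to $\mathrm{val}_Q$.
- If $P,Q,R$ are parity bits for disjoint sets $A,B$ and for $A\cup B$, their *addition table* is the map $+:P\times Q\to R$ that satisfies $\mathrm{val}_P+\mathrm{val}_Q=\mathrm{val}_R$ and changes its result whenever exactly one argument changes.

By uniqueness, if there are several ways to compute a link or a table, we can run all of them in parallel and obtain a single result.

We build new parity bits by two operations.

- **Sum.** If $P,Q$ are parity bits for disjoint sets, let $P\oplus Q$ consist of the two classes of $P\times Q$ under changing both entries at once. This is a parity bit for the union, and its addition table is the quotient map.
- **Gluing.** Suppose we have a non-empty family $(P_i)$ of parity bits for the same set, together with all links between them. The links divide the pairs $(i,p)$ with $p\in P_i$ into two classes. These classes form a parity bit, and we know its link to every $P_i$.

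### 7.2 Sums along splitting families

Let $\mathcal F$ be a splitting family on $C$, and let $(P_c)_{c\in C}$ be parity bits for pairwise disjoint sets $X_c$. An *$\mathcal F$-system* consists of a parity bit $R_A$ for $\bigcup_{c\in A}X_c$ for every $A\in\mathcal F$, together with the addition table for every partition of a member into two members.

**Lemma 13.** *The following can be done with polynomial resources.*

*(a) Construct an $\mathcal F$-system with $R_{\{c\}}=P_c$ for all $c$.*

*(b) Given two $\mathcal F$-systems for the same sets $X_c$ and the links at all singletons, compute the links at all members of $\mathcal F$.*

*Proof.* Both parts proceed by induction on $|A|$. Tables with an empty part are trivial.

(a) Let $|A|\ge2$. For every ordered partition $s=(A_0,A_1)$ of $A$ into non-empty members, put $Q_s=R_{A_0}\oplus R_{A_1}$. Let $s'=(B_0,B_1)$ be a second such partition. The four sets $A_i\cap B_j$ lie in $\mathcal F$, and we already have the tables that assemble each $A_i$ and each $B_j$ from them. For all $p_{ij}\in R_{A_i\cap B_j}$, the link $Q_s\to Q_{s'}$ satisfies
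$$[\,p_{00}+p_{01},\ p_{10}+p_{11}\,]\ \longmapsto\ [\,p_{00}+p_{10},\ p_{01}+p_{11}\,].$$
This holds when the $p_{ij}$ are the values of one assignment, and both sides change when a single $p_{ij}$ changes. So we can compute all links between the $Q_s$. We glue them to obtain $R_A$, and the addition tables come from the $Q_s$.

(b) For any partition $(A_0,A_1)$ of $A$ into non-empty members, the link at $A$ maps $p_0+p_1$ to the sum of the images of $p_0$ and $p_1$. ∎

Now let $\Phi$ be a non-empty set of splitting families on $C$. We build an $\mathcal F$-system for every $\mathcal F\in\Phi$, and an $(\mathcal F\wedge\mathcal F')$-system for every pair $\mathcal F,\mathcal F'\in\Phi$. The latter contains both an $\mathcal F$-system and an $\mathcal F'$-system. So Lemma 13(b) yields the links between all the bits $R_C$. Gluing these bits gives the *local sum* $\sigma_\Phi(P_c)_c$, a parity bit for $\bigcup_cX_c$.

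**Lemma 14.** *The following can be done with polynomial resources.*

*(a) From the values of the $P_c$ under an assignment, compute the value of $\sigma_\Phi(P_c)_c$.*

*(b) From links $P_c\to P'_c$, compute the link $\sigma_\Phi(P_c)_c\to\sigma_\Phi(P'_c)_c$.*

*(c) Given $\Phi$ on $C$, $\Phi'$ on $C'$, and parity bits $P_{cc'}$ for pairwise disjoint sets, compute the link*
$$\sigma_\Phi\big(\sigma_{\Phi'}(P_{cc'})_{c'}\big)_c\ \longrightarrow\ \sigma_{\Phi'}\big(\sigma_\Phi(P_{cc'})_c\big)_{c'}.$$

*Proof.* Part (a) is evaluation along the addition tables, and (b) follows from Lemma 13(b).

For (c), take $\mathcal F\in\Phi$ and $\mathcal F'\in\Phi'$, all pairs in parallel, and build an $(\mathcal F\times\mathcal F')$-system $R$. For fixed $c$, the bits $R_{\{c\}\times B}$ form an $\mathcal F'$-system. Lemma 13(b) therefore links $R_{\{c\}\times C'}$ to $\sigma_{\Phi'}(P_{cc'})_{c'}$. The bits $R_{A\times C'}$ form an $\mathcal F$-system, so a second application links $R_{C\times C'}$ to the left-hand side. By symmetry we can link it to the right-hand side as well. ∎

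### 7.3 Sums along dissections

Given a dissection, write $\sigma_t$ for $\sigma_{\Phi_t}$. For parity bits $P_x$ indexed by its points, define the sum $\Sigma_t(P_x)_x$ below a node $t$ recursively. It is $P_x$ if $t=\{x\}$, and otherwise it is the local sum $\sigma_t$ of the sums below the children of $t$. By Lemma 14(a), its value can be computed from the values of the $P_x$.

**Lemma 15.** *Given dissections of $V$ and $E$ and input bits $(T_{ve})_{v\in V,e\in E}$, one can compute with polynomial resources the link*
$$\Sigma_V\big(\Sigma_E(T_{ve})_e\big)_v\ \longrightarrow\ \Sigma_E\big(\Sigma_V(T_{ve})_v\big)_e.$$

*Proof.* For nodes $t$ and $s$ of the two trees, put
$$K(t,s)=\Sigma_t\big(\Sigma_s(T_{ve})_e\big)_v,\qquad K'(s)=\Sigma_s\big(\Sigma_V(T_{ve})_v\big)_e.$$
Below, $c$ and $c'$ range over the children of $t$ and $s$, and $\leftrightarrow$ denotes a link that we can compute.

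We first show, by induction on $t$, that $K(t,s)\leftrightarrow\sigma_s(K(t,c'))_{c'}$ for every inner node $s$. If $t$ is a leaf, the two sides are equal. Otherwise, the induction hypothesis and Lemma 14(b),(c) give
$$K(t,s)=\sigma_t\big(K(c,s)\big)_c\ \leftrightarrow\ \sigma_t\big(\sigma_s(K(c,c'))_{c'}\big)_c\ \leftrightarrow\ \sigma_s\big(\sigma_t(K(c,c'))_c\big)_{c'}=\sigma_s\big(K(t,c')\big)_{c'}.$$

Next we show $K(V,s)\leftrightarrow K'(s)$ by induction on $s$. If $s$ is a leaf, the two sides are equal. Otherwise,
$$K(V,s)\ \leftrightarrow\ \sigma_s\big(K(V,c')\big)_{c'}\ \leftrightarrow\ \sigma_s\big(K'(c')\big)_{c'}=K'(s).$$
The case $s=E$ is the claim.

All bits and links are tabulated by pairs of nodes, so we use polynomially many local sums. Each is built from existing sets and adds only polynomially many objects to their transitive closure. ∎

*Proof of Lemma 9.* Let $T_{ve}=\{e_0,e_1\}$ if $v\in e$, and $T_{ve}=\{0,1\}$ otherwise. We treat these as independent input bits, one for each position $(v,e)$.

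A node in the gadget of $v$ assigns values to row $v$: it takes its neighbour in $T_{ve}$ if $v\in e$, and $0$ elsewhere. Two nodes of the same gadget differ at an even number of positions. They therefore give the same value of the row sum $\Sigma_E(T_{ve})_e$, and we can compute this value. Adding the row values gives an element $p$ of the left-hand bit in Lemma 15.

For $e=\{v,w\}$, there are two assignments to column $e$ that put the same edge node at $(v,e)$ and $(w,e)$, and $0$ elsewhere. They differ at two positions, so they give the same value of the column sum. Adding the column values gives an element $q$ of the right-hand bit.

For the analysis, pick a node $v^{X_v}$ in each gadget, and let $\alpha$ be the resulting assignment. Let $\beta$ put $e_0$ at all positions $(v,e)$ with $v\in e$, and $0$ elsewhere. Then $p$ is the value of $\alpha$, and $q$ is the value of $\beta$. The two assignments differ at $\sum_v|X_v|\equiv|S|\pmod 2$ positions. Hence the link of Lemma 15 maps $p$ to $q$ if and only if $\mathfrak G^S$ is even. ∎

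## 8 Arbitrary base graphs – Proof of Theorem 4

A family of non-empty subsets of $X$ is *divisible* if it contains $X$ and every member with at least two elements is the disjoint union of two members. We do not require closure under intersections. A union of divisible families on $X$ is divisible. The following lemma is proved in the appendix.

**Lemma 16.** *If a group in $\Gamma_d$ acts on a non-empty set $X$ with at most $n$ elements, then $X$ has an invariant divisible family with $(n2^d)^{O(1)}$ members.*

Apply the lemma to the stabiliser of a vertex in $\mathrm{Aut}(G)$, and take the union of the at most $n$ translates of the resulting family. This gives an $\mathrm{Aut}(G)$-invariant divisible family $\mathcal F$ on $V$ of size $N^{O(1)}$.

For $v\in V$ and $b\in\mathbb F_2$, let $\mu(\{v\},b)$ consist of all sets that contain exactly one of $e_0,e_1$ for each $e\in E(v)$, contain nothing else, and in which the number of nodes $e_1$ has parity $b$. For $A\in\mathcal F$ with $|A|\ge2$, put
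$$\mu(A,b)=\big\{\{\mu(A_0,b_0),\mu(A_1,b_1)\}:\ A=A_0\uplus A_1,\ A_0,A_1\in\mathcal F,\ b_0+b_1=b\big\}.$$
Let $\mu_G=\mu(V,0)$. Its transitive closure has $O(n2^d+|\mathcal F|^2)$ elements, which gives property 1.

By induction on $|A|$, an automorphism $g$ of $G$ maps $\mu(A,b)$ to $\mu(gA,b)$, and flipping $e$ maps $\mu(A,b)$ to $\mu(A,b+|A\cap e|)$. As $|V\cap e|=2$, property 2 follows.

For property 3, read $\mu_G$ as a monotone circuit. The sets $\mu(A,b)$ are OR-gates, and the pairs are AND-gates. A set of edge nodes is an input, and it is true if it is the neighbourhood of a gadget node. The two kinds of gates are distinguished by the parity of the length of a membership chain down to an edge node. So one fixed sentence of least fixed-point logic evaluates the circuit.

The gate $\mu(\{v\},b)$ is true exactly if $b\equiv|S\cap\{v\}|\pmod 2$. By induction, $\mu(A,b)$ is true exactly if $b\equiv|S\cap A|\pmod 2$. Thus $\mu_G$ is true exactly if $|S|$ is even. ∎

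## 9 Discussion and future work

The CFI query needs no order on base graphs of bounded degree, nor on hypercubes. This is consistent with the lower bounds for hypercubes in [15, 18], which exclude fine preorders and symmetric XOR-circuits with restricted fan-in and fan-out. Our algorithm constructs neither. It computes the parity of a subcube once for every direction in which the subcube can be halved, and then glues the results. No direction is ever preferred.

We have not proved that one CPT program decides the query on *all* base graphs. For unbounded degree we obtain a uniform quasi-polynomial bound and a non-uniform polynomial bound. The exponent in Theorem 1 depends on $d$ because frames are listed explicitly, and a primitive group such as $S_m\wr S_k$ on $m^k$ points can be far too large for that. Section 5 and the appendix show how such groups can be handled through subsets of their coordinates. What is missing is a choiceless way to find these coordinates in an arbitrary graph. We conjecture that this is possible. By Theorem 4, a counterexample would have to exploit the difficulty of finding the right sets, since sufficiently symmetric ones always exist.

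Finally, the proof of Lemma 9 uses that every edge has exactly two endpoints. It therefore says nothing about unordered multipedes, the other candidate named in [17], where a variable occurs in many equations.

## Appendix: Proof of Lemma 16

The case analysis is similar in spirit to the treatment of primitive groups in [10]. Call a number *small* if it is at most $(n2^d)^c$ for an absolute constant $c$. We need two known results, both of which depend on the classification of finite simple groups.

First, a non-abelian simple subgroup $T$ of $S_d$ is either alternating or satisfies
$$|\mathrm{Aut}(T)|\le16^d.\tag{1}$$
Indeed, a faithful action of least degree is primitive, so a non-alternating $T$ has order at most $4^d$ [20]. Moreover, $T$ is generated by two elements [2], so $|\mathrm{Aut}(T)|\le|T|^2$.

The second result describes primitive linear groups. A *base* is a set of vectors whose pointwise stabiliser is trivial. The *fully deleted permutation module* of $S_m$ is the space of vectors of length $m$ with coordinate sum zero, modulo the constant vectors it contains.

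**Theorem 17** ([12, Theorem 1 and the comment following it]). *There is an absolute constant $C$ with the following property. Let $K\le\mathrm{GL}(W)$ be irreducible and primitive as a linear group over $\mathbb F_p$. Then $W$ is a vector space over an extension field $\mathbb F_q$ on which $K$ acts semilinearly, and there is a decomposition $W=W_0\otimes\dots\otimes W_r$ over $\mathbb F_q$, with $r\ge0$, such that:*

- *Up to scalars, the subgroup $K^0$ of $\mathbb F_q$-linear elements is contained in $L_0\otimes\dots\otimes L_r$, where $L_i\le\mathrm{GL}(W_i)$.*
- *$L_0$ has a base of size at most $C$.*
- *For $i\ge1$, the group $L_i$ is either a symmetric group on its fully deleted permutation module, or the normaliser of a classical group over a subfield on its natural module. The last term of the derived series of $L_i$ is contained in $K^0$.*

Let $H\in\Gamma_d$ act on $X$.

**Step 1: Reduction to primitive groups.** Suppose every primitive action of degree at most $n$ of a group in $\Gamma_d$ has an invariant divisible family of size at most $F$. We show by induction that $X$ has one of size at most $(2|X|-1)F$. The case $|X|=1$ is trivial.

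If $H$ is intransitive, divide $X$ into two invariant parts, and add $X$ to the union of their families. If $H$ is transitive, take a system of $b\ge2$ maximal proper blocks. Use a family for the primitive action on the blocks, read as a family of subsets of $X$. Add a family for one block under its stabiliser, together with its translates to the other blocks. The total size is at most $F+b(2|X|/b-1)F\le(2|X|-1)F$.

From now on, $H\le\mathrm{Sym}(X)$ is primitive and $M$ is a minimal normal subgroup. In particular, $M$ is transitive.

**Step 2: From subgroups to subsets.** A *ladder* for a group is a family of subgroups that contains the whole group, and in which every non-trivial member has a proper subgroup of index at most $d$ that is also a member. It suffices to find a small ladder $\mathcal L$ for $M$ that is invariant under conjugation by $H$.

To see this, consider all pairs $K'\le K$ in $\mathcal L$ of index at most $d$, and take all non-empty unions of $K'$-orbits that lie within one $K$-orbit. This family is invariant, contains $X$, and has at most $|\mathcal L|^2n2^d$ members. A union of several $K'$-orbits clearly splits into two members. For a single $K'$-orbit with at least two points, descend the ladder from $K'$ to the first subgroup that is intransitive on it. This writes the orbit as a union of several orbits of the required kind.

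**Step 3: Direct products.** Suppose $M=M_1\times\dots\times M_\ell$, where $H$ permutes the factors transitively and $2^\ell\le n$. Suppose also that $M_1$ has a small ladder that is invariant under the normaliser of $M_1$ in $H$. Conjugation then gives a well-defined ladder $\mathcal L_i$ for each $M_i$. The subgroups
$$K\times\prod_{j\in J}M_j\qquad(J\subseteq[\ell],\ i\in[\ell]\setminus J,\ K\in\mathcal L_i)$$
form an $H$-invariant ladder for $M$ of size at most $2^\ell\ell\,|\mathcal L_1|$, which is small.

**Step 4: $M$ is non-abelian.** Here $M=T^\ell$ for a simple group $T\le S_d$, and $2^\ell\le n$ by the O'Nan-Scott theorem [9]. The pointwise stabilisers in $T$ of the subsets of $[d]$ form a ladder that is invariant under inner automorphisms. Its images under $\mathrm{Aut}(T)$ together form a ladder with at most $2^d|\mathrm{Out}(T)|$ members. This number is small, by (1) or because $|\mathrm{Out}(A_m)|\le4$. Step 3 applies.

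**Step 5: $M$ is abelian.** Now $M$ is a vector space of size $|X|$ over $\mathbb F_p$, with $p\le d$, and $H$ acts on it irreducibly. Choose a decomposition $M=M_1\oplus\dots\oplus M_\ell$ permuted by $H$, with $\ell\ge1$ as large as possible. Then $2^\ell\le n$, the summands are permuted transitively, and the stabiliser of $W=M_1$ induces on $W$ an irreducible primitive linear group $K\in\Gamma_d$. By Step 3, we only need a small $K$-invariant ladder for $W$.

Apply Theorem 17. One-dimensional factors contribute only scalars, so we may assume that the dimensions $a_i$ of the $W_i$ satisfy $a_1\ge\dots\ge a_r\ge2$. Then
$$\prod_{i\ge2}|L_i|\ \le\ q^{\,a_1\sum_{i\ge2}a_i}\ \le\ q^{\,a_1\prod_{i\ge2}a_i}\ \le\ n.$$
We also have $|L_0|\le n^C$, $q\le n$ and $|K:K^0|\le n$. Hence $|K|\le n^{C+3}|L_1|$, where we put $|L_1|=1$ if $r=0$. There are three cases.

- If $r=0$ or $a_1\le8$, then $|L_1|\le n^8$, so $|K|$ is small.
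- If $a_1>8$ and $L_1$ is classical, then the associated simple group $T$ is a section of $K$ and so embeds into $S_d$. It is not alternating, and $|L_1|\le q\,|\mathrm{Aut}(T)|$. By (1), $|K|$ is small.
- If $a_1>8$ and $L_1=S_m$, then $K$ contains $A_m$ with small index, and $m\le d$.

In the first two cases, the $K$-translates of any complete flag of $\mathbb F_p$-subspaces form a small invariant ladder.

In the third case, $W$ is a direct sum $D_1\oplus\dots\oplus D_k$ of copies of the fully deleted permutation module of $A_m$ over $\mathbb F_p$, with $k\le\log_2n$. For $J\subseteq[m]$, let $D_i(J)\le D_i$ be the image of the vectors with coordinate sum zero that are supported in $J$. Removing a point from $J$ lowers the dimension of $D_i(J)$ by at most one. So the subspaces
$$D_1\oplus\dots\oplus D_{i-1}\oplus D_i(J)\qquad(i\in[k],\ J\subseteq[m])$$
form an $A_m$-invariant ladder with at most $k2^d$ members. Since $A_m$ has small index in $K$, the union of the $K$-translates of this ladder is small as well. ∎
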